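\documentclass{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\T}{{\rm T}}
\newcommand{\E}{{\sf E}}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\h}{{\sf h}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\dY}{{\sf d}_{\rm Y}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\rm d}}
\newcommand{\dm}{\,{\rm d}\mathfrak m}
\newcommand{\dn}{\,{\rm d}\nu_t}
\newcommand{\du}{{\rm d}u}
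\newcommand{\Hu}{\nabla{\rm d}u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\KS}{{\sf KS}^{1,2}}
\newcommand{\Cat}[1]{{\sf CAT}(#1)}
\newcommand{\DD}{\boldsymbol\Delta}
\newcommand{\lims}{\varlimsup}
\newcommand{\limi}{\varliminf}
\newcommand{\fr}{\hfill$\blacksquare$}
\newcommand{\step}[1]{\par\noindent\underline{\textsc{Step #1}}}

\title{The Hessian of $\Cat0$-valued maps: second order differentiability and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that maps with square integrable Laplacian from a $\RCD(K,N)$ space to a $\Cat0$-space, harmonic maps in particular, possess a Hessian. It takes values in the tangent cones of the target, it is locally square integrable, its trace is the Laplacian up to the drift of the source, and it is the coefficient of a second order Taylor expansion valid at almost every point in almost every direction. To our knowledge this is new already for harmonic maps on Euclidean domains.

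We also prove the Bochner-Eells-Sampson inequality with the whole Hilbert-Schmidt norm of the Hessian and with the term due to the curvature of the target, all constants being those of the smooth theory.
\end{abstract}

\tableofcontents

\section{Introduction}
Eells and Sampson \cite{ES} discovered that a smooth map $u$ from a manifold with Ricci curvature $\geq K$ to one with sectional curvature $\leq\kappa$ satisfies
\begin{equation}\label{eq:ES}
\tfrac12\Delta|\du|^2-\la\du,\nabla\Delta u\ra\geq|\Hu|^2+K|\du|^2-\kappa\big(|\du|^4-|\pi|^2\big).
\end{equation}
Here $\Hu$ is the Hessian, its trace $\Delta u$ is the tension field, $\pi$ is the pullback metric and, as everywhere below, norms are Hilbert-Schmidt ones. Much of the regularity and rigidity theory of harmonic maps comes from this inequality.

Starting with \cite{GS}, \cite{KS}, harmonic maps have been studied with values in $\Cat0$-spaces. They are locally Lipschitz if the source is a manifold \cite{KS}, an Alexandrov space \cite{ZZ18} or a $\RCD(K,N)$ space \cite{G23}, \cite{MS}. Recent works extend this to the heat flow \cite{LSSW}, \cite{ZZ26}, \cite{HZZ}, to small balls in $\Cat1$-spaces \cite{Ge} and to maps which are quantitatively close to being minimizers \cite{HW}. All these results are of first order. Further derivatives have been obtained when the target has additional structure, as for the buildings of \cite{GS}, by showing that outside of a small set the map locally takes values in a manifold. In a general $\Cat0$-space no such reduction is available.

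Accordingly, the known nonsmooth versions of \eqref{eq:ES} do not contain the Hessian. For harmonic maps on smooth sources, the inequality without the term $|\Hu|^2$ is proved in \cite{Fr}, \cite{FZ}. In \cite{ZZZ}, \cite{MS}, \cite{HZZ} the role of $|\du|$ is taken by the pointwise Lipschitz constant ${\rm lip}\,u$, and that of $|\Hu|$ by $|\nabla{\rm lip}\,u|$. Mondino and Semola point out in \cite{MS} that a notion of Hessian is what is missing in order even to state \eqref{eq:ES} for harmonic maps, and Gigli asks in \cite{G23} for a formula covering non-harmonic ones.

One second order object does exist. Gigli and Nobili \cite{GN} defined the Laplacian $\Delta u$ as the element of minimal norm in the minus-subdifferential of the Korevaar-Schoen energy, and identified it with the velocity of the gradient flow. They also observed that it cannot be recovered from $\du$ by Sobolev calculus, because it need not be tangent to the image of $u$ (see \cite[Example 4.20]{GN}). A Hessian has to face the same difficulty.

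\bigskip
\begin{quote}
We prove that every map in the domain of this Laplacian, and so every harmonic map, is twice differentiable at almost every point in almost every direction, and that its second derivative satisfies \eqref{eq:ES}; see Theorems \ref{thm:hess}, \ref{thm:bochner} and \ref{thm:taylor}.
\end{quote}
\bigskip

The definition is suggested by the chain rule. For $z$ in the target put $\Phi_z:=\frac12\dY^2(u,z)$. If everything is smooth and $a$ is a nonnegative symmetric tensor, then $w=\Hu(a)$ is the only tangent vector at $u(x)$ with
\begin{equation}\label{eq:idea}
\la w,\log_{u(x)}z\ra\geq(\pi-\Hess\Phi_z)(a)\qquad\text{for all }z.
\end{equation}
In general we define $\Hu(a)$ as the solution of \eqref{eq:idea} of least norm in the tangent cone. We obtain:
\begin{itemize}
\item[i)] existence and structure (Theorem \ref{thm:hess}): the part of $\Hu(a)$ tangent to the image of $u$ is linear in $a$, the norm of the normal part is sublinear, and $\Delta u=\Hu(\Id)+\du(b)$, where $b$ is the drift of the source;
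\item[ii)] inequality \eqref{eq:ES}, improved by the term $|\du(b)|^2/(N-n)$ if the source has essential dimension $n<N$ (Theorem \ref{thm:bochner}), and the resulting Calder\'on-Zygmund estimate;
\item[iii)] a Taylor formula (Theorem \ref{thm:taylor}), which on a Euclidean source says that for a.e.\ $(x,v)$
\[
\log_{u(x)}u(x+sv)=s\,\du(v)+\tfrac{s^2}2\Hu(v\otimes v)+o(s^2).
\]
\end{itemize}
No local compactness, dimension bound or extendability of geodesics is required of the target. The normal part of the Hessian can fail to be linear at every point, even for harmonic maps (Example \ref{ex:saddle}). We do not know whether `almost every direction' can be improved to `every direction'. For real valued maps, (ii) is the inequality of Gigli \cite{G18} and Han \cite{Han}.

\bigskip

The proofs rest on one estimate. As a substitute for $\exp_x^{-1}y$ we use the vector $\xi_t(x,y):=2t\nabla_x\log p_t(x,y)$, where $p_t$ is the heat kernel, and we show in Theorem \ref{thm:est} that
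\[
\log_{u(x)}u(y)-\du_x(\xi_t(x,y))
\]
is of order $t$ in quadratic mean, with the optimal constant. Its squared norm appears as the defect in an upper bound for $\int\dY^2(u(x),u(y))p_t(x,y)\dm(y)$. A matching lower bound comes from running the harmonic map heat flow for the same time $t$, and it is here that the main theorem of \cite{GN} is used. Weak limits of the rescaled remainder solve \eqref{eq:idea}. Strong convergence is then obtained along the trajectories of Regular Lagrangian Flows.

Some ideas are borrowed. Deriving a Bochner inequality from the expansion of a mean squared distance is the method of Freidin \cite{Fr}, who works on small spheres with the variation formulas of \cite{GS}; heat kernel means of distances are used in \cite{G23}, \cite{MS}. Normal coordinates at almost every point appear in \cite{AmB} for Alexandrov spaces, following Perelman, and a related correction of coordinates by quadratic polynomials is used in \cite{BMS}. Other sources are indicated where they are needed.

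\section{Calculus on the target and on the source}

\subsection{Tangent cones}\label{se:cones}
Throughout, $(\Y,\dY,\bar y)$ is a pointed, complete and separable $\Cat\kappa$-space with $\kappa\leq0$, and $\Z\subset\Y$ is countable and dense. By \cite[Propositions 4.21, 4.22]{GN}, separability is no restriction in the study of the Laplacian. We write $\log_yz\in\T_y\Y$ for the initial velocity of the geodesic from $y$ to $z$ parametrized on $[0,1]$, and we use the following facts, for which we refer to \cite[Section 2]{GN} and \cite{BH}.

The cone $\T_y\Y$ is $\Cat0$ and the multiples of the vectors $\log_yz$, $z\in\Z$, are dense in it. The map $\log_y$ is 1-Lipschitz, that is
\begin{equation}\label{eq:log}
2\la\log_yz,\log_yz'\ra\geq\dY^2(y,z)+\dY^2(y,z')-\dY^2(z,z').
\end{equation}
If $|w|=1$, then $-\la\cdot,w\ra$ is the Busemann function of the ray through $w$, hence it is convex and 1-Lipschitz. The sum $w\oplus w'$ is twice the midpoint of $w$ and $w'$. Bounded sequences have weakly converging subsequences, continuous convex functions are weakly lower semicontinuous, and weak convergence with convergence of norms is strong. Barycenters satisfy Jensen's inequality \cite{St}. Finally, an absolutely continuous curve $c$ in a $\Cat0$-space has a right derivative $c'_s=\lim_{h\downarrow0}h^{-1}\log_{c_s}c_{s+h}$ for a.e.\ $s$, and for every $z$
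\begin{equation}\label{eq:fv}
\tfrac{\d}{\d s}\tfrac12\dY^2(c_s,z)=-\la c'_s,\log_{c_s}z\ra\qquad\text{for a.e.\ }s.
\end{equation}

\begin{lemma}[Splitting]\label{le:split}
Let $L\colon\R^n\to\T_y\Y$ be such that $\la L(\cdot),w\ra$ is linear for every $w$. Then $E:=L(\R^n)$ is a Euclidean space, $L\colon\R^n\to E$ is linear, and $\T_y\Y$ splits isometrically as $E\times E^\perp$.
\end{lemma}
\begin{proof}
The form $\la L(\cdot),L(\cdot)\ra$ is bilinear, which gives the first two claims. Let $v\in E$ be a unit vector and $w\in\T_y\Y$. The 1-Lipschitz function $\la\cdot,v\ra=-\la\cdot,-v\ra$ increases with unit speed along the ray from $w$ asymptotic to $\R^+v$, and decreases with unit speed along the one asymptotic to $\R^+(-v)$. So these rays form a line parallel to $\R v$, and $\R v$ splits off by \cite[II.2.14]{BH}. We repeat this for an orthonormal basis of $E$.
\end{proof}
We write $w^\top,w^\perp$ for the two components of $w$, and $w+v$ for its translate by $v\in E$. Then $\la w+v,w'\ra=\la w,w'\ra+\la v,w'\ra$.

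\subsection{Heat kernel and normal coordinates}
Throughout, $(\X,\sfd,\mm)$ is a $\RCD(K,N)$ space with $N<\infty$, full support and essential dimension $n\geq1$, and $\Omega\subset\X$ is open. It is locally doubling and supports a local Poincar\'e inequality \cite{Ra}. Up to a null set, it is covered by countably many Borel sets admitting biLipschitz charts into $\R^n$ which send $\mm$ to absolutely continuous measures \cite{MN}, \cite{GP}, \cite{BS}. We fix a Borel orthonormal frame, so that vector fields become $\R^n$-valued functions.

Let $\Test$ be the algebra of $f\in D(\Delta)$ with $f,|\nabla f|,\Delta f\in L^\infty$ and $\Delta f\in W^{1,2}$. It is dense in $W^{1,2}$ and contains a cut-off function for every compact subset of an open set \cite{AMS}. We call $\Test_c^+(\Omega)$ the set of its nonnegative elements with compact support in $\Omega$. For $r\leq1$ there are cut-offs $\chi_r$ for $B_r(x)\subset B_{2r}(x)$ with $|\Delta\chi_r|\leq Cr^{-2}$ \cite{MN}. Every $f\in D(\Delta)$ has a Hessian in $L^2$, obeying the usual calculus rules \cite{G18}, and $|\nabla f|\in W^{1,2}$ with $|\nabla|\nabla f||\leq|\Hess f|$ \cite{DGP}.

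Let $\h_t$ be the heat flow, $p_t$ its kernel and $q_t(x,y):=\nabla_xp_t(x,y)$. For a.e.\ $x$ the identity $q_{t+s}(x,\cdot)=\h_sq_t(x,\cdot)$ holds for rational times, and we use it to define $q_t(x,\cdot)$ for all $t>0$. Notice that $\int q_t(x,\cdot)\dm=0$. We put
\[
\nu_t:=p_t(x,\cdot)\mm,\qquad\xi_t:=2t\,q_t(x,\cdot)/p_t(x,\cdot),
\]
leaving $x$ implicit. In double integrals we omit the measure $\mm\otimes\mm$. The two-sided Gaussian bounds and the derivative estimates of \cite{JLZ}, \cite{Da} give, for every $\lambda\geq0$,
\begin{equation}\label{eq:G}
e^{\lambda\sfd(x,y)/\sqrt t}\big(p_t+\sqrt t\,|q_t|+t|\partial_tp_t|\big)\leq C_\lambda\,p_{2t}\qquad\forall t\in(0,1].
\end{equation}
In particular, pairs $(x,y)$ at distance bounded from below will only contribute errors of order $o(t^k)$ for every $k$.

The Bakry-Ledoux estimate \cite{EKS} reads $|\nabla\h_sf|^2+\frac{4Ks^2}{N(e^{2Ks}-1)}|\Delta\h_sf|^2\leq e^{-2Ks}\h_s|\nabla f|^2$. Inserting it in $\h_t(f^2)-(\h_tf)^2=2\int_0^t\h_s|\nabla\h_{t-s}f|^2\,\d s$ we get
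\begin{equation}\label{eq:RP}
\int f^2\dn\geq\alpha_t\Big|\int fq_t\dm\Big|^2+\beta_t\Big(\int f\,\partial_tp_t\dm\Big)^2,
\end{equation}
where $\alpha_t=2t(1+Kt+O(t^2))$ and $\beta_t=\frac{2t^2}N(1+O(t))$. By density, for a.e.\ $x$ this holds for all $t\leq1$ and $f\in L^2(\nu_t)$. By duality,
\begin{equation}\label{eq:fisher}
\int(v\cdot\xi_t)^2\dn\leq4t^2\alpha_t^{-1}|v|^2\qquad\forall v\in\R^n.
\end{equation}

We write $f=o_p(r^k)$ at $x$ if $(\fint_{B_r(x)}|f|^p\dm)^{1/p}=o(r^k)$. If moreover $|f|^p\in L^1+L^\infty$, the Gaussian bounds give $\|f\|_{L^p(\nu_t)}=o(t^{k/2})$. The Poincar\'e inequality on dyadic balls shows that, for $k\geq0$,
\begin{equation}\label{eq:tele}
f=o_2(1)\ \text{ and }\ |\nabla f|=o_2(r^k)\qquad\Rightarrow\qquad f=o_2(r^{k+1}).
\end{equation}

Fix a countable $W^{1,2}$-dense subset of $\Test$. For a.e.\ $x$ it contains functions $\varphi=(\varphi^1,\dots,\varphi^n)$ whose gradients are independent at $x$, and $x$ is an $L^2$-Lebesgue point of $\nabla\varphi,\Hess\varphi,\Delta\varphi$. Composing $\varphi$ with a polynomial map of degree two we obtain a bounded Lipschitz map $\xi\colon\X\to\R^n$ with
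\[
\xi(x)=0,\qquad\nabla\xi(x)=\Id,\qquad\Hess\xi(x)=0.
\]
We call $\xi$ \emph{normal coordinates} at $x$, and $b(x):=\Delta\xi(x)$ the \emph{drift}. On a weighted manifold, $b$ is the gradient of the logarithm of the weight. By \eqref{eq:tele},
\begin{equation}\label{eq:normal}
\nabla\xi^i\cdot\nabla\xi^j-\delta_{ij}=o_2(r),\qquad\Delta\xi-b(x)=o_2(1).
\end{equation}
Likewise, any $f\in W^{1,2}_{loc}$ satisfies $f=f(x)+\nabla f(x)\cdot\xi+o_2(r)$ at a.e.\ $x$. If $f\in D(\Delta)$, we apply \eqref{eq:tele} first to the norm of the gradient of the remainder and then to the remainder, and find that at a.e.\ $x$
\begin{equation}\label{eq:twice}
f=f(x)+\nabla f(x)\cdot\xi+\tfrac12\Hess f(x)(\xi,\xi)+o_2(r^2).
\end{equation}

From now on $\theta$ is a standard Gaussian vector in $\R^n$, $\EE$ is the expectation with respect to it, and $\theta_t:=(\xi-tb(x))/\sqrt{2t}$.

\begin{lemma}[Gaussian asymptotics]\label{le:clt}
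For a.e.\ $x$ the following holds. If $\zeta\in C^\infty(\R^n)$ and its first two derivatives grow at most exponentially, then
\begin{equation}\label{eq:clt}
\int\zeta(\theta_t)\dn=\EE\zeta(\theta)+o(\sqrt t),\qquad\int\zeta(\theta_t)\frac{\xi_t}{\sqrt{2t}}\dn=\EE\nabla\zeta(\theta)+o(\sqrt t).
\end{equation}
Moreover,
\begin{equation}\label{eq:stein}
\int\zeta(\theta_t)(\xi-\xi_t)\dn=t\,b\,\EE\zeta(\theta)+o(t),\qquad\|\xi-\xi_t\|_{L^2(\nu_t)}=o(\sqrt t).
\end{equation}
\end{lemma}
\begin{proof}
For $s\in[0,t]$ let $Z_s(\eta):=\EE\zeta\big((\eta-sb+\sqrt{2(t-s)}\,\theta)/\sqrt{2t}\big)$, which solves $\partial_sZ+\Delta Z+b\cdot\nabla Z=0$ on $\R^n$. Then $U_s:=Z_s\circ\xi$ satisfies $U_t=\zeta(\theta_t)$ and
\[
|(\partial_s+\Delta)U_s|\leq Ce^{C\sfd(x,\cdot)/\sqrt t}\Big(\frac1t\sum_{i,j}|\nabla\xi^i\cdot\nabla\xi^j-\delta_{ij}|+\frac1{\sqrt t}|\Delta\xi-b|\Big).
\]
By \eqref{eq:G} and \eqref{eq:normal}, the integral of the right hand side against $p_s+\sqrt s|q_s|$ is $o(t^{-1/2})$, uniformly in $s\leq t$. Since $p_s(x,\cdot)$ and $q_s(x,\cdot)$ solve the heat equation, as $s$ goes from $0$ to $t$ the quantity $\int U_sp_s\dm$ changes by $o(\sqrt t)$ and $\int U_sq_s\dm$ changes by $o(1)$. Their limits as $s\downarrow0$ are $Z_0(0)$ and $\nabla Z_0(0)$. For the second one, notice that $U_s$ is an affine function of $\varphi$ up to $O(\sfd^2(x,\cdot))$, and that $|\nabla\h_s\varphi-\nabla\varphi|\leq C\sqrt s\,\|\Delta\varphi\|_\infty$ a.e. This proves \eqref{eq:clt}.

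The first claim in \eqref{eq:stein} follows because $\EE[\theta\zeta]=\EE\nabla\zeta$. For the second, expand $\int|\theta_t-\xi_t/\sqrt{2t}|^2\dn$: by \eqref{eq:clt} and \eqref{eq:fisher} it is at most $n-2n+n+o(1)$.
\end{proof}

\subsection{Twice differentiable functions}
We say that $f$ is \emph{twice differentiable} at $x$ if \eqref{eq:twice} holds with remainder $o_1(r^2)$ for some symmetric matrix. This matrix is unique by \eqref{eq:clt} and is still denoted $\Hess f(x)$. Put
\[
\rho^f_t:=t^{-1}\big(f-f(x)-\nabla f(x)\cdot\xi_t\big).
\]
If $f\in L^1+L^\infty$ is twice differentiable at $x$, Lemma \ref{le:clt} gives
\begin{equation}\label{eq:weakf}
\int\zeta(\theta_t)\rho_t^f\dn\to\EE\big[\zeta(\theta)\big(\Hess f(\theta,\theta)+b\cdot\nabla f\big)\big].
\end{equation}
The next statement is a version of a classical theorem of Calder\'on and Zygmund \cite{CZ}. The majorants are constructed by partial balayage, see \cite{GuS}. We denote by $\DD f$ the measure valued Laplacian and by $\Delta^af$ the density of its absolutely continuous part.

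\begin{proposition}\label{prop:CZ}
Let $f\in W^{1,2}_{loc}(\Omega)$ satisfy $\DD f\geq-h\mm$ with $h\in L^2_{loc}(\Omega)$. Then $f$ is twice differentiable a.e.\ and $\Delta^af=\tr\Hess f+b\cdot\nabla f$. Moreover, there are countably many $f_j\in D(\Delta)$ with this property: for a.e.\ $x$, some $f_j$ is $\geq f$ near $x$ and has the same value, gradient and Hessian as $f$ at $x$.
\end{proposition}
\begin{proof}
After multiplication by a cut-off we may assume that $f\in W^{1,2}(\X)$ and $\DD f=\mu+h'\mm$, with $\mu\geq0$ finite and $h'\in L^2$. Then $\mu$ extends to a positive continuous functional on $W^{1,2}$. For $\lambda\in\mathbb N$ let $w$ be the minimizer of
\[
\tfrac12\|w\|^2_{W^{1,2}}+\lambda\|w\|_{L^1}-\mu(w).
\]
Comparison with $|w|$ shows that $w\geq0$. The variations $w-s\min(w,\eps)$ give $\lambda\int\min(w,\eps)\dm\leq\eps\mu(\X)$, so that $\mm(\{w>0\})\leq\mu(\X)/\lambda$. General variations give $\DD w=-\mu+(w+k)\mm$ with $|k|\leq\lambda$. Hence $f+w$ coincides locally with a function in $D(\Delta)$.

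Since $\DD w\leq(w+\lambda)\mm$, we have $e^{-t}\h_tw\leq w+\lambda t$. By the Gaussian lower bound, a.e.\ $x'\in\{w=0\}$ then satisfies $\fint_{B_r(x')}w\dm\leq Cr^2$ for all $r\leq1$. Let $x$ be a density point of $\{w=0\}$ and $\eps>0$. For small $r$, the ball $B_r(x)$ is covered with bounded overlap by balls of radius $\eps r$ centered at such points $x'$. Thus $w=o_1(r^2)$ at $x$. Applying \eqref{eq:twice} to $f+w$ and letting $\lambda\to\infty$, we obtain the differentiability and the majorants.

Finally, let $P(\xi)$ be the Taylor polynomial of $f$ at $x$. Then $\int(f-P(\xi))\Delta\chi_r\dm=o(\mm(B_r(x)))$, and $\Delta(P(\xi))$ has Lebesgue value $\tr\Hess f+b\cdot\nabla f$ at $x$. The formula for $\Delta^af$ follows by differentiation of measures.
\end{proof}

\subsection{The differential of a Sobolev map}
Let $u\in\KS(\Omega,\Y_{\bar y})$, extended by $\bar y$ outside $\Omega$. We recall from \cite{GT} (see \cite[Theorem 4.9]{GN}) that the energy density $e=|\du|^2$ is the $L^1_{loc}$-limit of $(n+2)r^{-2}\fint_{B_r(x)}\dY^2(u(x),u)\dm$, and that $\sqrt e$ bounds the gradient of the composition of $u$ with any 1-Lipschitz function. We shall always write
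\[
d_z:=\dY(u,z),\qquad\Phi_z:=\tfrac12d_z^2,\qquad\ell(x,y):=\log_{u(x)}u(y),\qquad\Phi(x,y):=\tfrac12|\ell(x,y)|^2.
\]
The Poincar\'e inequality for the functions $d_z$, $z\in\Z$, and the maximal theorem provide, for every compact $C\subset\Omega$, a function $k\in L^2(\X)$ such that outside a null set
\begin{equation}\label{eq:haj}
\dY(u(x),u(y))\leq\sfd(x,y)\big(k(x)+k(y)\big)\qquad\forall x\in C,\ y\in\X.
\end{equation}
We need the differential as a map into the tangent cone; compare with \cite{DGPS}.

\begin{proposition}[Differential]\label{prop:du}
For a.e.\ $x\in\Omega$ there are a splitting $\T_{u(x)}\Y=E_x\times E_x^\perp$ and a linear surjection $\du=\du_x\colon\R^n\to E_x$, with squared norm $e(x)$, such that
\begin{equation}\label{eq:du}
|\ell(x,\cdot)-\du(\xi)|=o_2(r),\qquad\nabla\Phi_z(x)\cdot v=-\la\du(v),\log_{u(x)}z\ra\quad\forall z\in\Z,\ v\in\R^n.
\end{equation}
\end{proposition}
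\begin{proof}
By \eqref{eq:haj}, almost all of $\Omega$ is covered by countably many Borel sets $A$ on which $u=\tilde u\circ\iota$, where $\iota$ is a biLipschitz chart and $\tilde u$ is Lipschitz. We extend $\iota$ to a Lipschitz map on $\X$ and, by the Kirszbraun theorem of \cite{LS}, $\tilde u$ to a Lipschitz map on $\R^n$. Apply \eqref{eq:fv} on lines with rational directions, together with Rademacher's theorem. For a.e.\ $p\in\R^n$ and all rational $v$ we find that $L(v):=\lim_{h\downarrow0}h^{-1}\log_{\tilde u(p)}\tilde u(p+hv)$ exists, and that
\[
-\la L(v),\log_{\tilde u(p)}z\ra=v\cdot\nabla\tfrac12\dY^2(\tilde u,z)(p)\qquad\forall z\in\Z.
\]
The difference quotients are equiLipschitz in $v$, so this holds for all $v$, with locally uniform convergence. Lemma \ref{le:split} applies to $L$.

Put $\du_x:=L\circ\nabla\iota(x)$, with $p=\iota(x)$, and keep as $E_x$ only its image. The first expansion in \eqref{eq:du} holds on $A$ by that of $\iota$. The complement of $A$ is negligible by \eqref{eq:haj}, if $x$ is a density point of $A$ and an $L^2$-Lebesgue point of $k$. The second identity is the chain rule on $A$. Finally, the formula for the energy density of real valued functions gives $r^{-2}\fint_{B_r(x)}\xi\otimes\xi\dm\to\Id/(n+2)$ for a.e.\ $x$ along a sequence of radii, whence $|\du_x|^2=e(x)$.
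\end{proof}

Since any point can be added to $\Z$, the second identity in \eqref{eq:du} holds a.e.\ for each $z\in\Y$. The pullback metric is $\pi(v,v'):=\la\du(v),\du(v')\ra$, and $\tr\pi=e$. By \eqref{eq:du},
\begin{equation}\label{eq:blow}
\big|\ell/\sqrt{2t}-\du(\theta_t)\big|\to0\qquad\text{in }L^2(\nu_t),\text{ for a.e.\ }x.
\end{equation}
Put $G_t(x):=\int\Phi(x,\cdot)\dn$. If $w$ is an $L^2$ section of the pullback $u^*\T_G\Y$ (see \cite[Section 4.1]{GN}) and $\psi$ is bounded and Lipschitz, then in $L^1_{loc}(\Omega)$
\begin{equation}\label{eq:first}
\frac{G_t}t\to e,\qquad\frac1{\sqrt t}\int\la w(x),\ell\ra\dn\to0,\qquad\frac1t\int(\psi-\psi(x))\la w(x),\ell\ra\dn\to2\la w,\du(\nabla\psi)\ra.
\end{equation}
Indeed, \eqref{eq:blow} and \eqref{eq:clt} give convergence a.e., while \eqref{eq:haj} and \eqref{eq:G} give the equi-integrable bound $G_t/t\leq C(k^2+\h_{2t}(k^2))$.

\section{The Laplacian and the distance functions}

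\subsection{Variations of the energy}
Fix $\bar u\in\KS(\Omega,\Y_{\bar y})$. Let $\E(u):=\frac12\int_\Omega|\du|^2\dm$ if $u\in\KS(\Omega,\Y_{\bar y})$ and $\dY(u,\bar u)\in W^{1,2}_0(\Omega)$, and $\E(u):=+\infty$ otherwise. This is $n+2$ times the energy of \cite{GN}, so that real valued maps get the usual Laplacian. For $\Omega=\X$ the boundary condition is void.

The domain $D(\Delta_{\bar u})$ is the set of maps at which $\E$ has finite slope. It contains the harmonic maps, for which $\Delta u=0$, and the harmonic map heat flow at all positive times. \emph{From now on $u\in D(\Delta_{\bar u})$ is fixed, and $\tau=\Delta u$ is its Laplacian.} What we need from \cite[Theorem 3.10, Proposition 4.5]{GN} is that $\tau$ is an $L^2$ section of $u^*\T_G\Y$ with
\begin{equation}\label{eq:sub}
\|\tau\|_{L^2}=|\partial^-\E|(u),\qquad\E(v)\geq\E(u)-\int\la\tau,\log_uv\ra\dm\quad\forall v\in L^2(\Omega,\Y_{\bar y}),
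\end{equation}
and that the gradient flow trajectory $(u_s)$ starting from $u$ is Lipschitz, stays in $D(\Delta_{\bar u})$, and satisfies
\begin{equation}\label{eq:flow}
h^{-1}\log_{u_s}u_{s+h}\to\Delta u_s\quad\text{strongly in $L^2$ as }h\downarrow0,\qquad\text{for every }s\geq0.
\end{equation}

Let $S(r):=\sinh(\sqrt{-\kappa}\,r)/\sqrt{-\kappa}$, or $S(r):=r$ if $\kappa=0$, and let $\omega(r):=rS'(r)/S(r)-1$. Then $\omega\geq0$ and $\omega(r)=-\frac\kappa3r^2+O(r^4)$. The following is the target variation formula of \cite{GS}, \cite{Fr}, with the Laplacian included.

\begin{lemma}[Variations towards a point]\label{le:target}
Let $z\in\Y$ and $\phi=\phi_0\,\eta(d_z)$, where $\phi_0\in\Lip_c(\Omega)$ and $\eta\in C^1$ are nonnegative and $\eta(r)+(1+r)|\eta'(r)|$ is bounded. Then
\[
\delta_z(\phi):=\int\la\log_uz,\phi\tau+\du(\nabla\phi)\ra-\phi e\dm\geq\int\phi\,\omega(d_z)\big(e-|\nabla d_z|^2\big)\dm\geq0.
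\]
\end{lemma}
\begin{proof}
Write $r:=d_z$. For small $\eps>0$ let $v(x)$ be the point of the geodesic from $z$ to $u(x)$ at distance $r_\eps(x):=(1-\eps\phi(x))r(x)$ from $z$. Then
\[
\dY(v(x),v(y))\leq\dY(u(x),u(y))+\eps|\phi(x)-\phi(y)|\min(r(x),r(y)),
\]
so the assumptions on $\eta$ give $\E(v)<\infty$. Triangle comparison and the law of cosines give
\[
S^2\big(\tfrac{\dY(v(x),v(y))}2\big)\leq S^2\big(\tfrac{r_\eps(x)-r_\eps(y)}2\big)+\tfrac{S(r_\eps(x))S(r_\eps(y))}{S(r(x))S(r(y))}\Big(S^2\big(\tfrac{\dY(u(x),u(y))}2\big)-S^2\big(\tfrac{r(x)-r(y)}2\big)\Big).
\]
Divide by $t/2$ and pass to the limit in law under $\nu_t$, using \eqref{eq:blow}. We get an inequality between quadratic forms in $\theta$, whose trace is
\[
|\d v|^2\leq|\nabla r_\eps|^2+\frac{S^2(r_\eps)}{S^2(r)}\big(e-|\nabla r|^2\big)\qquad\text{a.e.\ on }\{r>0\}.
\]
On $\{r=0\}$ both energy densities vanish. By Fatou's lemma,
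\[
\lims_{\eps\downarrow0}\frac{\E(v)-\E(u)}\eps\leq-\int\nabla r\cdot\nabla(\phi r)+\phi(1+\omega(r))\big(e-|\nabla r|^2\big)\dm.
\]
By \eqref{eq:sub} the quotient is at least $-\int\phi\la\tau,\log_uz\ra\dm$. We conclude by \eqref{eq:du}.
\end{proof}

\begin{lemma}[Localized subdifferential inequality]\label{le:W}
For $v\in\KS(\Omega,\Y_{\bar y})$ and nonnegative $\psi\in\Lip_c(\Omega)$,
\[
\frac12\int\psi\big(|\d v|^2-e\big)\dm\geq\int\psi\big(|\du||\d v|-e\big)\dm\geq-\int\la\log_uv,\psi\tau+\du(\nabla\psi)\ra\dm.
\]
\end{lemma}
\begin{proof}
The first inequality is elementary. Integrating $\delta_{v(y)}(\psi p_t(\cdot,y))\geq0$ in $y$ we get
\[
\int\psi e\dm\leq\iint\la\log_{u(x)}v(y),(\psi\tau+\du(\nabla\psi))(x)\ra p_t+\iint\psi(x)\la\log_{u(x)}v(y),\du_x(q_t)\ra.
\]
As $t\downarrow0$ the first double integral tends to $\int\la\log_uv,\psi\tau+\du(\nabla\psi)\ra\dm$. The second would vanish if $v(y)$ were replaced by $v(x)$, since $q_t(x,\cdot)$ has mean zero. As $\log_{u(x)}$ is 1-Lipschitz, \eqref{eq:fisher} bounds it by
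\[
\int\psi\Big(\frac e{\alpha_t}\int\dY^2(v(x),v)\dn\Big)^{1/2}\dm,
\]
which tends to $\int\psi|\du||\d v|\dm$ by \eqref{eq:first}.
\end{proof}

\subsection{Pointwise minimality of the Laplacian}
Let $\varrho_z:=(1+d_z^2)^{1/2}$. Lemma \ref{le:target} with $\phi=\phi_0/\varrho_z$ gives
\begin{equation}\label{eq:varrho}
\DD\varrho_z\geq\varrho_z^{-1}\big(e-|\nabla\varrho_z|^2-\la\tau,\log_uz\ra\big)\mm\geq-|\tau|\mm.
\end{equation}
Thus Proposition \ref{prop:CZ} applies to $\varrho_z$. Since $\Phi_z=\frac12(\varrho_z^2-1)$, we put
\[
\Hess\Phi_z:=\varrho_z\Hess\varrho_z+\nabla\varrho_z\otimes\nabla\varrho_z,\qquad\Delta^a\Phi_z:=\tr\Hess\Phi_z+b\cdot\nabla\Phi_z=\varrho_z\Delta^a\varrho_z+|\nabla\varrho_z|^2.
\]
If $f_j$ is a majorant of $\varrho_z$ at $x$, then $\frac12(f_j^2-1)$ is a majorant of $\Phi_z$, and it is twice differentiable by \eqref{eq:twice}. So \eqref{eq:weakf} gives, for a.e.\ $x$, all $z\in\Z$ and all nonnegative $\zeta\in C_c^\infty(\R^n)$,
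\begin{equation}\label{eq:weakPhi}
\lims_{t\downarrow0}\int\zeta(\theta_t)\rho_t^{\Phi_z}\dn\leq\EE\big[\zeta(\theta)\big(\Hess\Phi_z(\theta,\theta)+b\cdot\nabla\Phi_z\big)\big].
\end{equation}
The next formula is a quantitative form of Ishihara's characterization of harmonic maps by convex functions \cite{Is}.

\begin{proposition}\label{prop:min}
The function $g_z:=\Delta^a\Phi_z-e+\la\tau,\log_uz\ra$ is nonnegative, and $\int\phi g_z\dm\leq\delta_z(\phi)$ for nonnegative $\phi\in\Lip_c(\Omega)$. Moreover,
\begin{equation}\label{eq:min}
|\tau|(x)=\sup_{z\in\Z\setminus\{u(x)\}}\frac{(e-\Delta^a\Phi_z)^+(x)}{d_z(x)}\qquad\text{for a.e.\ }x\in\Omega.
\end{equation}
\end{proposition}
\begin{proof}
The first claim is contained in \eqref{eq:varrho}. For the second, test $\DD\varrho_z\geq(\Delta^a\varrho_z)\mm$ with $\phi\varrho_z$. This is allowed by approximation and Fatou's lemma, as $\Delta^a\varrho_z\geq-|\tau|\in L^2$.

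Call $\sigma$ the supremum in \eqref{eq:min}. From $g_z\geq0$ we get $\sigma\leq|\tau|$. From the second claim we get
\[
\int\la\log_uz,\du(\nabla\phi)\ra+\phi\sigma d_z-\phi e\dm\geq0
\]
for $z\in\Z$, hence for all $z\in\Y$. Let $\E(v)<\infty$ and $f:=\dY(u,v)\in W^{1,2}_0(\Omega)$. The proof of Lemma \ref{le:W}, started from the last inequality, gives
\[
\frac12\int\psi\big(|\d v|^2-e\big)\dm\geq-\int\big(\psi\sigma+|\du||\nabla\psi|\big)f\dm.
\]
If $f$ is bounded, by approximation we can take $\psi=\min(1,f/\eps)$. Then $f|\nabla\psi|\leq|\nabla f|1_{\{0<f<\eps\}}$, and $|\d v|^2=e$ a.e.\ on $\{f=0\}$. Letting $\eps\downarrow0$ we obtain $\E(v)\geq\E(u)-\int\sigma f\dm$.

If $f$ is unbounded, we apply this to the map $v_M$ obtained by moving from $u$ towards $v$ for a distance $\min(f,M)$. It agrees with $v$ on $\{f\leq M\}$ and $|\d v_M|\leq C(|\du|+|\d v|)$, so $\E(v_M)\to\E(v)$ as $M\to\infty$. Hence $|\partial^-\E|(u)\leq\|\sigma\|_{L^2}$, and \eqref{eq:sub} forces $\sigma=|\tau|$.
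\end{proof}

\section{A second order estimate}
For a.e.\ $x\in\Omega$ we consider the rescaled Taylor remainder
\[
\rho_t:=t^{-1}\big(\ell(x,\cdot)-\du(\xi_t)\big)\colon\X\to\T_{u(x)}\Y
\]
and the quantities
\[
A_t:=\int\la\ell,\du(q_t)\ra\dm(y),\qquad R_t:=\frac{2G_t}{t^2}-\frac{4A_t}t+\frac{4e}{\alpha_t},\qquad\bar R_T:=\frac32\int_0^1R_{sT}\sqrt s\,\d s.
\]
Expanding the square and using \eqref{eq:fisher}, we see that
\begin{equation}\label{eq:Rrho}
\int|\rho_t|^2\dn\leq R_t.
\end{equation}
Our goal is a sharp bound on $\bar R_T$. In this section $\psi\in\Test_c^+(\Omega)$ is fixed, $\chi\in\Test^+_c(\Omega)$ is a cut-off equal to 1 near its support, and
\[
I_0:=\int\psi e\dm,\quad I_1:=\int e\Delta\psi\dm,\quad I_2:=\int\la\tau,\du(\nabla\psi)\ra\dm,\quad I_3:=\int\psi|\tau|^2\dm.
\]
We estimate in two ways the function $\gamma(t):=\int\psi G_t\dm-tI_0$, which is $o(t)$ by \eqref{eq:first}.

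\subsection{A differential identity}
For a function $\phi(x,y)$ put $\D_t(\phi):=\int\delta_{u(y)}\big(\phi(\cdot,y)p_t(\cdot,y)\big)\dm(y)$. By Lemma \ref{le:target} this is a positive linear functional. When we write $\D_t(\psi)$, we regard $\psi$ as a function of $x$.

\begin{lemma}\label{le:ode}
As $t\downarrow0$ we have $\D_t(\psi)=o(\sqrt t)$ and
\begin{equation}\label{eq:ode}
\gamma'(t)-\frac{\gamma(t)}{2t}+\frac t4\int\psi R_t\dm=t\big(I_1-I_2-\tfrac K2I_0\big)+o(t).
\end{equation}
\end{lemma}
\begin{proof}
Put $B_t:=\iint\la\ell,\du(\nabla\psi)(x)\ra p_t$ and $M_t:=\iint\psi(x)\la\ell,\tau(x)\ra p_t$. Both are $o(\sqrt t)$ by \eqref{eq:first}.

\step1 We write $\partial_tp_t=\Delta_xp_t$ and integrate by parts in $x$. By \eqref{eq:du} and \eqref{eq:first},
\begin{equation}\label{eq:id}
\gamma'(t)=\int\psi(A_t-e)\dm+\int G_t\Delta\psi\dm-B_t=\int\psi(A_t-e)\dm+tI_1-B_t+o(t).
\end{equation}
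The definition of $R_t$ can be rewritten as
\begin{equation}\label{eq:A}
\int\psi(A_t-e)\dm=\frac{\gamma(t)}{2t}-\frac t4\int\psi R_t\dm-\frac{Kt}2I_0+o(t).
\end{equation}
Since $R_t\geq0$, these give $(\gamma(t)/\sqrt t)'\leq o(1)$. Hence $\gamma(t)\leq o(t^{3/2})$, and \eqref{eq:A} yields
\begin{equation}\label{eq:D}
0\leq\D_t(\psi)=\int\psi(A_t-e)\dm+B_t+M_t\leq o(\sqrt t).
\end{equation}

\step2 By \eqref{eq:id} and \eqref{eq:A}, it remains to show that $B_t=tI_2+o(t)$. This replaces the domain variation formula, and we deduce it from the symmetry of $\Phi$. Let $\phi(x,y):=\chi(x)\psi(y)$. Then
\[
\D_t(\phi)=\iint\psi(y)\,\Phi\,\Delta_x(\chi p_t)-\int\chi e\,\h_t\psi\dm+\iint\phi\,\la\ell,\tau(x)\ra p_t.
\]
Up to $o(t)$, the first integral equals $\iint\psi(y)\Phi\,\partial_tp_t=\gamma'(t)+I_0$, the second equals $I_0+tI_1$, and the third equals $M_t+2tI_2$ by \eqref{eq:first}. Comparing with \eqref{eq:id} and \eqref{eq:D} we find
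\[
\D_t(\phi)-\D_t(\psi)=2tI_2-2B_t+o(t).
\]
On the other hand, $|\phi(x,y)-\psi(x)|p_t\leq C\sqrt t\,\chi(x)p_{2t}$ by \eqref{eq:G}. So the left hand side is bounded in absolute value by $C\sqrt t\,\D_{2t}(\chi)$, which is $o(t)$ by Step 1 applied to $\chi$.
\end{proof}

\subsection{A lower bound from the gradient flow}
\begin{lemma}\label{le:lower}
We have
\[
\limi_{T\downarrow0}\frac{\gamma(T)}{T^2}\geq\frac12I_1-I_2-\frac12I_3-\frac\kappa3\int\psi\big(e^2-|\pi|^2\big)\dm,
\]
the last term being absent if $\kappa=0$.
\end{lemma}
\begin{proof}
Let $(u_s)$ be the gradient flow trajectory from $u$, and let $e_s$ be the energy density of $u_s$.

\step1 Lemma \ref{le:W} and \eqref{eq:flow} at $s=0$ give
\begin{equation}\label{eq:es}
\int\psi e_s\dm\geq I_0-2s(I_2+I_3)+o(s),\qquad\int\psi\,\dY^2(u_s,u)\dm=s^2I_3+o(s^2).
\end{equation}
Applied with arbitrary weights, the lemma also gives $\limi_{s\downarrow0}\int\sqrt{ee_s}\dm\geq\int e\dm$. Since the energy does not increase, $e_s\to e$ in $L^1(\Omega)$.

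Let $v\in L^2(\Omega,\Y_{\bar y})$. The curve $s\mapsto\dY(u_s,v)\in L^2(\Omega)$ is Lipschitz, so $\frac12\dY^2(u_s,v)$ is differentiable in $L^1$ for a.e.\ $s$. By \eqref{eq:log} and \eqref{eq:flow}, its derivative is at least $-\la\Delta u_s,\log_{u_s}v\ra$. By \eqref{eq:fv} in the space $L^2(\Omega,\Y_{\bar y})$, these two functions have the same integral. Hence they coincide, for a.e.\ $s$.

\step2 Take $j\in C^2([0,\infty))$ with $j(0)=j'(0)=0$ and with $j''$ compactly supported and valued in $[0,-\kappa/3)$. If $\kappa=0$, take $j=0$. Put
\[
F(\sigma):=\sigma+T^2j(\sigma/T),\qquad J(\sigma):=j'(\sigma)+2\sigma j''(\sigma).
\]
Then $F'\geq1$ and, for small $T$, $r^2F''(r^2/2)\leq\omega(r)$ for all $r$. Fix $x$ in the support of $\psi$ and let $\phi_s:=\chi p_{T-s}(x,\cdot)$ and $r_s:=\dY(u_s,u(x))$. We use Step 1 with $v=u(x)$ on the support of $\chi$, and then Lemma \ref{le:target} for $u_s$ with $\phi=\phi_sF'$. Evaluating $F$ and its derivatives at $r_s^2/2$, we get for a.e.\ $s\in(0,T)$
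\[
\begin{split}
\frac\d{\d s}\int\phi_sF\dm&\leq\int F\,(\partial_s+\Delta)\phi_s-\phi_s\Big(F'e_s+r_s^2F''|\nabla r_s|^2+F'\omega(r_s)\big(e_s-|\nabla r_s|^2\big)\Big)\dm\\
&\leq\int F\,(\partial_s+\Delta)\phi_s-\phi_s\Big(1+TJ\big(\tfrac{r_s^2}{2T}\big)\Big)e_s\dm.
\end{split}
\]
The term containing $(\partial_s+\Delta)\phi_s$ is supported away from $x$, so it is negligible. Integrating in $s$, and then in $x$ against $\psi$, we obtain
\begin{equation}\label{eq:duh}
\begin{split}
\int\psi G_T\dm\geq{}&\frac12\int\psi\,\dY^2(u_T,u)\dm+\int_0^T\!\!\int\chi e_s\,\h_{T-s}\psi\dm\,\d s\\
&+T^2\Big(\int_0^1\Theta_T(\lambda)\,\d\lambda-\iint\psi(x)j(\Phi/T)p_T\Big)+o(T^2),
\end{split}
\end{equation}
where, for $s=(1-\lambda)T$,
\[
\Theta_T(\lambda):=\iint\psi(x)\,J\Big(\frac{\dY^2(u_s(y),u(x))}{2T}\Big)\chi(y)e_s(y)\,p_{\lambda T}.
\]

\step3 Since $e_s\to e$ in $L^1$, we have $\int\chi e_s\h_{T-s}\psi\dm=\int\psi e_s\dm+(T-s)I_1+o(T)$. So by \eqref{eq:es} the first two terms on the right of \eqref{eq:duh} add up to at least
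\[
TI_0+T^2\big(\tfrac12I_1-I_2-\tfrac12I_3\big)+o(T^2).
\]
The function $r\mapsto J(r^2/2)$ is bounded and uniformly continuous, and $\dY(u_s,u)/\sqrt T\to0$ in $L^2$. Thus, with vanishing errors, in $\Theta_T$ we can replace $e_s$ by $e$, then $u_s$ by $u$, and then $\chi(y)e(y)$ by $e(x)$. With $P:=\pi(\theta,\theta)$, it follows from \eqref{eq:blow} that the bracket in \eqref{eq:duh} converges to
\[
\int\psi\Big(e\int_0^1\EE J(\lambda P)\,\d\lambda-\EE j(P)\Big)\dm=\int\psi\int_0^12\lambda\,\EE\big[j''(\lambda P)\big(eP-|\pi\theta|^2\big)\big]\,\d\lambda\dm.
\]
The equality is the Gaussian integration by parts $\frac\d{\d\lambda}\EE j(\lambda P)=\EE[ej'(\lambda P)+2\lambda j''(\lambda P)|\pi\theta|^2]$. Now $eP-|\pi\theta|^2$ is nonnegative and has mean $e^2-|\pi|^2$. We conclude by letting $j''$ increase to $-\kappa/3$.
\end{proof}

For a smooth map, the integral of the left hand side of \eqref{eq:ES} against $\psi$ equals
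\begin{equation}\label{eq:gamma2}
\Gamma_2(u;\psi):=\int\tfrac12|\du|^2\Delta\psi+\la\Delta u,\du(\nabla\psi)\ra+\psi|\Delta u|^2\dm=\tfrac12I_1+I_2+I_3.
\end{equation}
This expression makes sense for every $u\in D(\Delta_{\bar u})$.

\begin{theorem}[Estimate of the remainder]\label{thm:est}
For every $\psi\in\Test_c^+(\Omega)$,
\[
\lims_{T\downarrow0}\int\psi\bar R_T\dm\leq2\Gamma_2(u;\psi)+\int\psi\Big(|\tau|^2-2Ke+2\kappa\big(e^2-|\pi|^2\big)\Big)\dm.
\]
\end{theorem}
\begin{proof}
Divide \eqref{eq:ode} by $\sqrt t$ and integrate over $(0,T)$. This gives
\[
\int\psi\bar R_T\dm=4I_1-4I_2-2KI_0-6\gamma(T)/T^2+o(1),
\]
and we apply Lemma \ref{le:lower}.
\end{proof}
By Fatou's lemma the same bound holds for $\int\psi\Lambda\dm$, where $\Lambda:=\limi_{k\to\infty}\bar R_{1/k}$. In particular $\Lambda<\infty$ a.e.

\section{The Hessian of a $\Cat0$-valued map}

\subsection{Definition and structure}
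For symmetric matrices $H,a$ we write $H(a):=\sum_{i,j}H_{ij}a_{ij}$.

\begin{definition}[Hessian]\label{def:hess}
For a.e.\ $x\in\Omega$ and every nonnegative symmetric $n\times n$ matrix $a$, let
\[
\mathcal S_x(a):=\big\{w\in\T_{u(x)}\Y\ :\ \la w,\log_{u(x)}z\ra\geq(\pi-\Hess\Phi_z)(a)\quad\forall z\in\Z\big\}.
\]
If this closed convex set is not empty, $\Hu(a)$ is its element of minimal norm. We put $Q(v):=\Hu(v\otimes v)$ and
\[
|\Hu|^2:=\tfrac12\big(\EE|Q(\theta)|^2-|\Hu(\Id)|^2\big).
\]
\end{definition}

\begin{remark}{\rm
For a smooth map into a Hadamard manifold, $(\pi-\Hess\Phi_z)(a)$ equals $\la\Hu(a),\log_uz\ra$ minus a nonnegative term of order $d_z^2$. Letting $z\to u(x)$, we see that $\mathcal S_x(a)$ consists of the classical Hessian only. For $\Y=\R^k$ it consists of the Hessian of \cite{G18}. Since $\EE H(\theta,\theta)^2=2|H|^2+(\tr H)^2$ for symmetric $H$, in both cases $|\Hu|$ is the Hilbert-Schmidt norm.
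}\fr\end{remark}

The Hessian is Borel in $(x,a)$. Indeed, by weak compactness, the existence of $w\in\mathcal S_x(a)$ with $|w|\leq\lambda$ and $\la w,\log_uz'\ra\geq\lambda'$ can be tested on rational multiples of the vectors $\log_uz$, $z\in\Z$, with finitely many inequalities at a time and arbitrarily small errors.

We call a sequence $t_j\downarrow0$ \emph{good} at $x$ if $\sup_jR_{t_j}(x)<\infty$. Good sequences exist whenever $\Lambda(x)<\infty$.

\begin{theorem}[Existence and structure of the Hessian]\label{thm:hess}
Let $\X$ be a $\RCD(K,N)$ space, $\Omega\subset\X$ open, $\Y$ a separable $\Cat0$-space and $u\in D(\Delta_{\bar u})$. Then for a.e.\ $x\in\Omega$:
\begin{itemize}
\item[i)] $\Hu(a)$ exists for every positive definite $a$, $Q(v)$ exists for a.e.\ $v$, and $\EE|Q(\theta)|^2<\infty$.
\item[ii)] All elements of $\mathcal S_x(a)$ have the same tangential component, which is linear in $a$. The function ${\sf n}(a):=|\Hu(a)^\perp|$, set to $+\infty$ if $\mathcal S_x(a)=\emptyset$, is sublinear and lower semicontinuous.
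\item[iii)] $\Delta u=\Hu(\Id)+\du(b)$.
\item[iv)] Along every good sequence, for $\zeta\in C_c^\infty(\R^n)$ and for $\zeta=1$,
\[
\int\zeta(\theta_t)\rho_t^\top\dn\to\EE\big[\zeta(\theta)\big(Q(\theta)^\top+\du(b)\big)\big],\qquad\limi\int|\rho_t^\perp|^2\dn\geq\EE|Q(\theta)^\perp|^2.
\]
\end{itemize}
\end{theorem}
\begin{proof}
We write $\log$ for $\log_{u(x)}$.

\step1 We produce elements of $\mathcal S_x(a)$. By \eqref{eq:log} and \eqref{eq:du},
\[
\la\rho_t,\log z\ra\geq t^{-1}\Phi(x,\cdot)-\rho_t^{\Phi_z}.
\]
Let $\zeta\in C_c^\infty(\R^n)$ be nonnegative with $\EE\zeta=1$, and let $a_\zeta:=\EE[\zeta(\theta)\,\theta\otimes\theta]$. By \eqref{eq:blow} and \eqref{eq:weakPhi},
\[
\limi_{t\downarrow0}\int\zeta(\theta_t)\la\rho_t,\log z\ra\dn\geq(\pi-\Hess\Phi_z)(a_\zeta)+\la\du(b),\log z\ra\qquad\forall z\in\Z.
\]
Let $w_t$ be the barycenter of $\rho_t$ with respect to the normalization of $\zeta(\theta_t)\nu_t$. Along a good sequence $w_t$ is bounded, by \eqref{eq:Rrho}. By Jensen's inequality and weak upper semicontinuity of $\la\cdot,\log z\ra$, every weak limit $w$ satisfies
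\begin{equation}\label{eq:inS}
w-\du(b)\in\mathcal S_x(a_\zeta).
\end{equation}
Every positive definite matrix has the form $a_\zeta$, so the first part of (i) is proved.

\step2 We prove (iii). By the definition of $g_z$, we have $w-\du(b)\in\mathcal S_x(\Id)$ if and only if
\begin{equation}\label{eq:SId}
\la w,\log z\ra\geq e-\Delta^a\Phi_z=\la\tau,\log z\ra-g_z\qquad\forall z\in\Z.
\end{equation}
By Proposition \ref{prop:min}, $\tau$ is the solution of \eqref{eq:SId} of least norm. We claim that every solution has $w^\top=\tau^\top$. Then translation by $\du(b)$ preserves minimality, and (iii) follows.

Choose Borel maps $z_t\colon\X\to\Z$ with $\dY(z_t,u)\leq t^2$. Replacing $u(y)$ by $z_t(y)$ changes $\D_t(\psi)$ by $O(t^{3/2})$. So Proposition \ref{prop:min} and Lemma \ref{le:ode} give $\iint\psi(x)g_{z_t(y)}(x)p_t=o(\sqrt t)$. Hence for a.e.\ $x$ there is a sequence $t\downarrow0$ along which every solution $w$ of \eqref{eq:SId} satisfies
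\[
\int\big(\la\tau,\log z_t\ra-\la w,\log z_t\ra\big)^+\dn\leq\int g_{z_t(y)}(x)\dn(y)=o(\sqrt t).
\]
By \eqref{eq:blow} this means $\EE\la\tau^\top-w^\top,\du(\theta)\ra^+=0$, which proves the claim.

\step3 We prove (ii). If $w\in\mathcal S_x(a)$ and $w'\in\mathcal S_x(a')$, then by concavity $w\oplus w'\in\mathcal S_x(a+a')$. Moreover
\[
(w\oplus w')^\top=w^\top+w'^\top,\qquad|(w\oplus w')^\perp|\leq|w^\perp|+|w'^\perp|.
\]
Take $a'=\lambda\Id-a$ with $\lambda$ large, and fix $w'$ by Step 1. Since $\mathcal S_x(\lambda\Id)=\lambda\mathcal S_x(\Id)$, Step 2 shows that $w^\top$ is determined by $a$. The displayed relations then give linearity and sublinearity. If $a_k\to a$ and ${\sf n}(a_k)$ is bounded, weak limits of $\Hu(a_k)$ lie in $\mathcal S_x(a)$. This gives lower semicontinuity.

\step4 We return to Step 1. The tangential component is affine and the squared norm of the normal one is convex. So \eqref{eq:inS} and (ii) give the first claim in (iv) for $\zeta\in C_c^\infty$, together with
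\[
\limi\int\zeta(\theta_t)|\rho_t^\perp|^2\dn\geq{\sf n}(a_\zeta)^2\qquad\text{if }\zeta\geq0,\ \EE\zeta=1.
\]
The case $\zeta=1$ of the first claim follows because $\rho_t$ is bounded in $L^2(\nu_t)$ and the laws of $\theta_t$ are tight. Let now $(\zeta_i)$ be a smooth partition of unity on $\R^n$ with supports of diameter at most $\eps$, and let $a_i:=a_{\zeta_i/\EE\zeta_i}$. Summing, we get
\[
\limi\int|\rho_t^\perp|^2\dn\geq\EE\sum_i\zeta_i(\theta)\,{\sf n}(a_i)^2.
\]
As $\eps\downarrow0$, the matrices $a_i$ with $\zeta_i(\theta)>0$ tend to $\theta\otimes\theta$. By lower semicontinuity and Fatou's lemma, the left hand side is at least $\EE\,{\sf n}(\theta\otimes\theta)^2$. This completes (iv) and (i).
\end{proof}

By (ii), the function $a\mapsto|\Hu(a)|$ is convex and lower semicontinuous, so $|\Hu(\Id)|\leq\EE|Q(\theta)|$. As $Q$ is 2-homogeneous and $\EE|\theta|^4=n(n+2)$, we also have $(\EE|Q(\theta)|)^2\leq\frac n{n+2}\EE|Q(\theta)|^2$. Therefore
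\begin{equation}\label{eq:norms}
\tfrac12\EE|Q(\theta)|^2\geq|\Hu|^2\geq\tfrac1{n+2}\EE|Q(\theta)|^2\geq\tfrac1n|\Hu(\Id)|^2.
\end{equation}

\begin{remark}{\rm
All our results hold for every choice of $\Z$, and the Hessian does not depend on $\Z$ once this set is large enough. Indeed, the functions $|\Hu(a)|$ increase with $\Z$, and one countable set realizes their essential suprema for all rational positive definite $a$. Outside a null set, a further enlargement leaves these norms unchanged. By convexity and lower semicontinuity it then leaves unchanged the norms for all $a$, and hence the minimal elements.
}\fr\end{remark}

\begin{example}\label{ex:saddle}{\rm
The set $\Y:=\{y_3\geq y_1y_2\}\subset\R^3$ with its length metric is $\Cat0$, by \cite{ABB}. On a planar disc, $u(x):=(x_1,x_2,x_1x_2)$ minimizes the energy among maps into $\R^3$, hence among maps into $\Y$. Here $E_x^\perp$ is the half-line spanned by the inner unit normal $\mathbf n=(\mathbf n_1,\mathbf n_2,\mathbf n_3)$. If $z$ is close to a point of a short inner normal segment at $u(x)$, then $d_z$ is the Euclidean distance near $x$. Such points give ${\sf n}(a)\geq2a_{12}\mathbf n_3$, while ${\sf n}(\Id)=0$. So the normal part of the Hessian is linear at no point.
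}\fr\end{example}

\subsection{The Bochner-Eells-Sampson inequality with Hessian term}

\begin{theorem}[Bochner inequality]\label{thm:bochner}
Let $\X$ be a $\RCD(K,N)$ space of essential dimension $n$, $\Omega\subset\X$ open, $\Y$ a separable $\Cat\kappa$-space with $\kappa\leq0$ and $u\in D(\Delta_{\bar u})$. Then $|\Hu|\in L^2_{loc}(\Omega)$ and, with $\Gamma_2$ as in \eqref{eq:gamma2}, every $\psi\in\Test_c^+(\Omega)$ satisfies
\[
\Gamma_2(u;\psi)\geq\int\psi\Big(|\Hu|^2+\frac{|\du(b)|^2}{N-n}+K|\du|^2-\kappa\big(|\du|^4-|\pi|^2\big)\Big)\dm.
\]
If $N=n$, then $\du(b)=0$ and the second term is omitted.
\end{theorem}
\begin{proof}
Fix $x$ as in Theorem \ref{thm:hess} with $\Lambda(x)<\infty$, and put $W:=Q(\theta)+\du(b)$. By (ii) and (iii) of that theorem,
\[
\EE W^\top=\tau^\top,\qquad\EE|W|^2-|\tau|^2=\EE|Q(\theta)|^2-|\Hu(\Id)|^2=2|\Hu|^2.
\]
In view of Theorem \ref{thm:est}, it is enough to prove that
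\begin{equation}\label{eq:goal}
\Lambda(x)\geq\EE|W|^2+2\la v,\du(b)\ra-\tfrac{N-n}2|v|^2\qquad\forall v\in E_x
\end{equation}
and to optimize in $v$.

\step1 Let $\mu(t):=\int\ell^\top\dn$ and $\Xi\in C_c^\infty(\R^n;E_x)$. Apply \eqref{eq:RP} to the components of $f:=\ell^\top-t\,\Xi(\theta_t)$. Completing the square, we get
\[
\int|f|^2\dn-4t\int\la f,\du(q_t)\ra\dm+\frac{4t^2e}{\alpha_t}\geq\beta_t\Big|\int f\,\partial_tp_t\dm\Big|^2.
\]
By the definitions of $R_t$ and $\rho_t$, this is the same as
\begin{equation}\label{eq:dim}
R_t\geq\int|\rho_t^\perp|^2+2\la\Xi(\theta_t),\rho_t^\top\ra-|\Xi(\theta_t)|^2\dn+\frac{\beta_t}{t^2}\big|\mu'(t)-m_t\big|^2,
\end{equation}
where $m_t:=t\int\Delta(\Xi(\theta_t))\dn$. By \eqref{eq:normal} and \eqref{eq:clt}, $m_t\to\frac12\EE\Delta\Xi=\frac12\EE[(|\theta|^2-n)\Xi]$.

The choice $\Xi=0$ gives $|\mu'(t)|^2\leq CR_t$. So $R_t-2\la v,\mu'(t)\ra$ can stay bounded from above only along good sequences. The last term of \eqref{eq:dim} is at least $2\la v,\mu'(t)-m_t\ra-(\frac N2+o(1))|v|^2$. Therefore Theorem \ref{thm:hess}(iv) gives
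\[
\limi_{t\downarrow0}\big(R_t-2\la v,\mu'(t)\ra\big)\geq\EE\Big[|W^\perp|^2+2\big\la\Xi,W^\top-\tfrac12(|\theta|^2-n)v\big\ra-|\Xi|^2\Big]-\tfrac N2|v|^2.
\]
We take the supremum in $\Xi$. Since $\EE(|\theta|^2-n)^2=2n$ and $\EE[(|\theta|^2-n)W^\top]=2\Hu(\Id)^\top$, the result is
\begin{equation}\label{eq:dim2}
\limi_{t\downarrow0}\big(R_t-2\la v,\mu'(t)\ra\big)\geq\EE|W|^2-2\la v,\tau^\top-\du(b)\ra-\tfrac{N-n}2|v|^2.
\end{equation}

\step2 Choose $T_j\downarrow0$ with $\bar R_{T_j}\to\Lambda(x)$, and let $\mu_j(s):=\mu(sT_j)/T_j$ for $s\in(0,1)$. The derivatives $\mu_j'$ are bounded in $L^2(\sqrt s\,\d s)$. Along good sequences, $\mu(t)/t=\int\rho_t^\top\dn$ tends to $\tau^\top$. So by Chebyshev's inequality $\mu_j(s)\to s\tau^\top$ in measure, and thus $\mu_j'\rightharpoonup\tau^\top$ in $L^2(\sqrt s\,\d s)$. Averaging \eqref{eq:dim2} over $t=sT_j$ with the weight $\frac32\sqrt s$, we obtain \eqref{eq:goal}.
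\end{proof}

\begin{corollary}
With the assumptions of Theorem \ref{thm:bochner}:
\begin{itemize}
\item[i)] If $u$ is harmonic, then $\frac12\Delta|\du|^2\geq|\Hu|^2+K|\du|^2-\kappa(|\du|^4-|\pi|^2)$ weakly in $\Omega$.
\item[ii)] If $\Omega=\X$, then $\int|\Hu|^2-\kappa(|\du|^4-|\pi|^2)\dm\leq\int|\Delta u|^2-K|\du|^2\dm$.
\end{itemize}
\end{corollary}
\begin{proof}
In (i) we have $\Delta u=0$. For (ii), use cut-offs which equal 1 on larger and larger balls and have uniformly bounded gradient and Laplacian, constructed as in \cite{AMS}.
\end{proof}

\subsection{The second order Taylor formula}
So far the Hessian is only related to weak limits of $\rho_t$, and only by an inequality in the normal directions. We now show that it is a second derivative in the strong sense.

Let $g\in\Test$ and $V:=\nabla g$. We write $Vf:=V\cdot\nabla f$ and $\nabla_VV:=\Hess g\,V$. By \cite{AT}, $V$ has a unique Regular Lagrangian Flow $(F_s)_{s\in\R}$. It has the group property a.e., and $e^{-C|s|}\mm\leq(F_s)_\sharp\mm\leq e^{C|s|}\mm$. For $f\in W^{1,2}$ and a.e.\ $x$, the function $s\mapsto f(F_s(x))$ is in $W^{1,2}_{loc}$ with derivative $Vf(F_s(x))$.

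The first point is that the pointwise Hessian of $\varrho_z$ does not miss a negative singular part.

\begin{lemma}\label{le:distr}
Let $z\in\Z$ and $k:=\Hess\varrho_z(V,V)+\nabla\varrho_z\cdot\nabla_VV$. Then $k\in L^1_{loc}(\Omega)$ and
\begin{equation}\label{eq:distr}
-\int V\varrho_z\ {\rm div}(\phi V)\dm\geq\int\phi k\dm
\end{equation}
for every nonnegative $\phi\in W^{1,2}\cap L^\infty$ with compact support in $\Omega$.
\end{lemma}
\begin{proof}
Put $\psi:=\phi\,e^{-|V|^2/2}$ and, for $f\in W^{1,2}(\X)$,
\[
\Psi_t(x,y):=\cosh\frac{g(y)-g(x)}{\sqrt{2t}},\qquad L_tf(x):=\int\Psi_t\,\rho_t^f\dn=\frac1t\int\Psi_t\,(f-f(x))\dn-2\nabla f\cdot N_t,
\]
where $N_t(x):=\int\Psi_tq_t\dm(y)$.

\step1 The functionals $f\mapsto\int\psi L_tf\dm$ are bounded on $W^{1,2}$, uniformly for small $t$. We use \eqref{eq:G} and the spectral bound $\iint(f(y)-f(x))^2p_t\leq2t\|\nabla f\|_2^2$. Since $\Psi_tp_t$ is symmetric, the first term of $L_t$ contributes at most
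\[
\frac Ct\iint|\psi(x)-\psi(y)|\,|f(x)-f(y)|\,p_{2t}\leq C\|\nabla\psi\|_2\|\nabla f\|_2.
\]
For $N_t$ we argue as in Lemma \ref{le:clt}, with $U_s:=\exp\big(\frac{t-s}{2t}|V|^2(x)\big)\Psi_t(x,\cdot)$. This function is constant up to $O(\sfd^2(x,\cdot))$, so $\int U_sq_s\dm\to0$ as $s\downarrow0$. Computing $(\partial_s+\Delta)U_s$ we get
\[
|N_t(x)|\leq C\int_0^t\frac1{\sqrt s}\int\Big(\frac{\big||V|^2-|V|^2(x)\big|}t+\frac1{\sqrt t}\Big)\,\d\nu_{2s}\,\d s.
\]
This is bounded in $L^2_{loc}$ because $|V|^2\in W^{1,2}$.

\step2 For a.e.\ $x$ at which $f$ is twice differentiable,
\begin{equation}\label{eq:Lt}
L_tf\to e^{|V|^2/2}\big(\tr\Hess f+b\cdot\nabla f+\Hess f(V,V)\big).
\end{equation}
Indeed, with $\cosh(V(x)\cdot\theta_t)$ in place of $\Psi_t$, this is \eqref{eq:weakf}. The two weights differ by $O(\sqrt t)$ in $L^2(\nu_t)$, by \eqref{eq:twice} for $g$. Apart from the Taylor remainder of $f$, which is negligible for both weights, $\rho_t^f$ is $o(t^{-1/2})$ in $L^2(\nu_t)$ by \eqref{eq:stein}. This proves \eqref{eq:Lt}.

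If $f\in\Test$, expanding the square and using \eqref{eq:fisher} and the spectral theorem gives
\[
\iint|\rho_t^f|^2p_t\leq C\big(\|\Delta f\|_2^2+\|\nabla f\|_2^2\big).
\]
So $L_tf$ is bounded in $L^2$. Integrating \eqref{eq:Lt} against $\psi$ and then by parts, we obtain
\begin{equation}\label{eq:Lt2}
\int\psi L_tf\dm\to-\int\nabla f\cdot\nabla\phi+Vf\ {\rm div}(\phi V)+\phi\,\nabla f\cdot\nabla_VV\dm.
\end{equation}
By Step 1 and density, \eqref{eq:Lt2} holds for all $f\in W^{1,2}$.

\step3 Take $f\in W^{1,2}$ equal to $\varrho_z$ near the support of $\phi$. The function $(1+\dY^2(\cdot,z))^{1/2}$ is convex, so $\varrho_z(y)-\varrho_z(x)\geq-\la\ell(x,y),\log_{u(x)}z\ra/\varrho_z(x)$. With \eqref{eq:du} this gives $\rho_t^{\varrho_z}\geq-|\rho_t|$. Hence, up to a term vanishing in $L^1$, $L_tf\geq-C\sqrt{R_t}$ on the support of $\phi$. By Theorem \ref{thm:est}, this lower bound is bounded in $L^2$ along some sequence $t\downarrow0$. So Fatou's lemma applies to \eqref{eq:Lt}. It shows that $\phi k$ is integrable and, by \eqref{eq:Lt2}, that
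\[
-\int\nabla\varrho_z\cdot\nabla\phi+V\varrho_z\ {\rm div}(\phi V)\dm\geq\int\phi\,(\Delta^a\varrho_z+k)\dm.
\]
Replace $g$ by $\lambda g$, divide by $\lambda^2$ and let $\lambda\to\infty$.
\end{proof}

\begin{lemma}[Second derivative along the flow]\label{le:along}
For a.e.\ $x$ and every $z\in\Z$, the second derivative of $s\mapsto\Phi_z(F_s(x))$ is a measure on $\{s:F_s(x)\in\Omega\}$. Its singular part is nonnegative and its density is $\big(\Hess\Phi_z(V,V)+\nabla\Phi_z\cdot\nabla_VV\big)(F_s(x))$.
\end{lemma}
\begin{proof}
By the chain rule it suffices to prove the same for $\varrho_z$. Given a cut-off $\chi$ supported in $\Omega$, put $w:=\chi V\varrho_z\in L^2$ and $\tilde k:=\chi k+V\chi\,V\varrho_z\in L^1$. By \eqref{eq:distr},
\begin{equation}\label{eq:transp}
-\int w\,{\rm div}(\phi V)\dm\geq\int\phi\tilde k\dm
\end{equation}
for all nonnegative $\phi\in W^{1,2}\cap L^\infty$. We extend this to nonnegative $\phi\in L^2\cap L^\infty$ with ${\rm div}(\phi V)\in L^2$, by the commutator estimate of \cite{AT}. For $f\in\Test$ and $0<\sigma<\eps\leq1$, integration by parts gives
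\[
\frac\d{\d\sigma}\int\h_{\eps-\sigma}f\ V\h_\sigma\phi\dm=\int2\Hess g(\nabla\h_{\eps-\sigma}f,\nabla\h_\sigma\phi)+\h_{\eps-\sigma}f\ \nabla\Delta g\cdot\nabla\h_\sigma\phi\dm.
\]
The right hand side is bounded by $C\|f\|_2\|\phi\|_\infty(\sigma(\eps-\sigma))^{-1/2}$. As $\sigma\downarrow0$, the integral on the left tends to $\int\h_\eps f\,({\rm div}(\phi V)-\phi\Delta g)\dm$. So $V\h_\eps\phi$ is bounded in $L^2$, and ${\rm div}((\h_\eps\phi)V)\rightharpoonup{\rm div}(\phi V)$ in $L^2$. We can thus pass to the limit in \eqref{eq:transp} written for $\h_\eps\phi$.

Now take $\phi=\int\eta(s)\phi_s\,\d s$, where $\eta\in C_c^1(\R)$ is nonnegative and $\phi_s\mm=(F_s)_\sharp(1_A\mm)$ for a bounded Borel set $A$. Then ${\rm div}(\phi V)=\int\eta'(s)\phi_s\,\d s$. As $A,\eta,\chi$ are arbitrary, \eqref{eq:transp} says that $(\varrho_z\circ F_s)''\geq k\circ F_s$ in the sense of distributions along a.e.\ trajectory.

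For the majorants $f_j\in D(\Delta)$ of Proposition \ref{prop:CZ}, the analogue of \eqref{eq:distr} is an equality, so the same argument gives an equality along a.e.\ trajectory. Two functions of one variable with derivatives of bounded variation have the same pointwise second derivative a.e.\ on the set where they agree. Since the sets $\{f_j=\varrho_z\}$ cover almost all of $\Omega$, the density of $(\varrho_z\circ F_s)''$ is exactly $k\circ F_s$.
\end{proof}

\begin{theorem}[Taylor formula]\label{thm:taylor}
Let $\X,\Omega,\Y,u$ be as in Theorem \ref{thm:hess}. Let $\varphi^1,\dots,\varphi^n\in\Test$, and let $U\subset\Omega$ be the set where their gradients are linearly independent. Then for a.e.\ $v\in\R^n$ the flow of $V:=\sum_iv_i\nabla\varphi^i$ has the following property. For a.e.\ $x\in U$ the curve $s\mapsto u(F_s(x))$ has a Lipschitz representative $c$ near $s=0$, with $c_0=u(x)$, and
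\[
\lim_{s\downarrow0}\frac2{s^2}\Big(\log_{u(x)}c_s-s\,\du(V)\Big)=\Hu(V\otimes V)+\du(\nabla_VV)\qquad\text{strongly in }\T_{u(x)}\Y.
\]
\end{theorem}
Recall that countably many such sets $U$ cover almost all of $\Omega$.
\begin{proof}
We first reduce the statement to one about curves.

\step1 Let $D:=\det(\nabla\varphi^i\cdot\nabla\varphi^j)\in W^{1,2}$. On $\{D\geq\eps\}$ a change of variables gives
\[
\int_{|v|\leq1/\eps}|Q(V)|^2\,\d v\leq C_\eps\EE|Q(\theta)|^2.
\]
By \eqref{eq:norms} and Theorem \ref{thm:bochner}, for a.e.\ $v$ we then have $|Q(V)|1_{\{D\geq\eps\}}\in L^2_{loc}(\Omega)$ for all $\eps>0$. Fix such $v$.

Along a.e.\ trajectory $D$ has a continuous representative. Let $\mathcal I$ be an open interval on which it is positive and $F_s(x)\in\Omega$. The functions $d_z\circ F_s$, $z\in\Z$, have derivatives bounded by $(|\du||V|)\circ F_s$, so $u(F_s(x))$ has a locally absolutely continuous representative $c$ on $\mathcal I$. By \eqref{eq:fv} and \eqref{eq:du}, for a.e.\ $s$ we have $c'_s=\du(V)$, and the reversed curve has right derivative $-c_s'$. Put
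\[
f_z(s):=\tfrac12\dY^2(c_s,z),\qquad w_s:=\big(Q(V)+\du(\nabla_VV)\big)(F_s(x)),
\]
so that $|w|\in L^1_{loc}(\mathcal I)$. By Lemma \ref{le:along} and Theorem \ref{thm:hess}(ii), for a.e.\ $s$ the vector $w_s$ is the solution of least norm of
\begin{equation}\label{eq:curve}
\la w,\log_{c_s}z\ra\geq|c'_s|^2-f_z''(s)\qquad\forall z\in\Z.
\end{equation}
By the same lemma,
\begin{equation}\label{eq:curve2}
f_z''\geq|c'|^2-\la w,\log_cz\ra\qquad\text{in the sense of distributions,}
\end{equation}
first for $z\in\Z$ and then, by continuity, for all $z\in\Y$. By the group property and the bounds on $(F_s)_\sharp\mm$, it is enough to prove the expansion at a.e.\ $s\in\mathcal I$.

\step2 We claim that $c$ is locally Lipschitz and that
\begin{equation}\label{eq:speed}
(|c'|^2)'\geq2\la w,c'\ra\qquad\text{in the sense of distributions.}
\end{equation}
Since $(f_z')^2\leq2f_z|c'|^2$, \eqref{eq:curve2} gives $(\sqrt{\eps+2f_z})''\geq-|w|$, hence $\dY(c,z)''\geq-|w|$. The oscillation of $\dY(c,z)$ on compact intervals is bounded independently of $z$, so its derivative is locally bounded independently of $z$. Thus $c$ is locally Lipschitz.

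Now integrate \eqref{eq:curve2} on $(s-h,s)$ with $z=c_{s-h}$. The right derivative of $f_z$ at $s-h$ vanishes, and for a.e.\ $s$ its left derivative at $s$ is at most $|c'_s|\int_{s-h}^s|c'_\sigma|\,\d\sigma$. Therefore
\[
\frac12\int_{s-h}^s|c'_s|^2-|c'_\sigma|^2\,\d\sigma\geq-\int_{s-h}^s\la w_\sigma,\log_{c_\sigma}c_{s-h}\ra\,\d\sigma.
\]
Divide by $h^2$ and let $h\downarrow0$. As distributions in $s$, the left hand side tends to $\frac14(|c'|^2)'$ and, by dominated convergence, the right hand side tends to $\frac12\la w,c'\ra$. This is \eqref{eq:speed}.

\step3 We bound the deviation of a chord from the tangent; estimates of this kind for curves of bounded geodesic curvature are due to \cite{AB}. Fix a rational $s_1\in\mathcal I$, let $z:=c_{s_1}$ and, for $s<s_1$, put $\lambda:=s_1-s$ and
\[
P(s):=|\log_{c_s}z-\lambda c'_s|^2=2f_z+2\lambda f_z'+\lambda^2|c'|^2.
\]
By \eqref{eq:curve2} and \eqref{eq:speed},
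\[
P'=2\lambda\big(f_z''-|c'|^2\big)+\lambda^2(|c'|^2)'\geq-2\lambda\la w,\log_cz-\lambda c'\ra\geq-2\lambda|w|\sqrt P.
\]
Since $P(s)\to0$ as $s\uparrow s_1$, for a.e.\ $s<s_1$ we get
\begin{equation}\label{eq:bow}
\big|\log_{c_s}c_{s_1}-(s_1-s)c'_s\big|\leq\int_s^{s_1}(s_1-\sigma)|w_\sigma|\,\d\sigma.
\end{equation}
By continuity, for a.e.\ $s$ this holds for all $s_1>s$ in $\mathcal I$.

\step4 We conclude by the weak-to-strong argument of \cite[Theorem 3.10]{GN}. Let $s$ be as above, a Lebesgue point of $|w|$ and a point of twice differentiability of all the $f_z$, $z\in\Z$. Put
\[
w^h:=2h^{-2}\big(\log_{c_s}c_{s+h}-hc'_s\big).
\]
By \eqref{eq:bow}, $\lims_{h\downarrow0}|w^h|\leq|w_s|$. By \eqref{eq:log}, for $z\in\Z$,
\[
\la w^h,\log_{c_s}z\ra\geq\frac2{h^2}\Big(\tfrac12\dY^2(c_s,c_{s+h})+f_z(s)+hf'_z(s)-f_z(s+h)\Big)\to|c'_s|^2-f_z''(s).
\]
So every weak limit of $w^h$ solves \eqref{eq:curve} and has norm at most $|w_s|$. By minimality it equals $w_s$. The norms then converge too, and the convergence is strong.
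\end{proof}

\begin{corollary}[Twice differentiability on Euclidean domains]
Let $\Omega\subset\R^n$ be open, $\Y$ a separable $\Cat0$-space and $u\colon\Omega\to\Y$ a harmonic map or, more generally, an element of $D(\Delta_{\bar u})$. Then for a.e.\ $x\in\Omega$
\[
\mathop{\rm ap\,lim}_{v\to0}\frac{\sfd_{u(x)}\big(\log_{u(x)}u(x+v),\ \du(v)+\frac12\Hu(v\otimes v)\big)}{|v|^2}=0,
\]
where $\sfd_{u(x)}$ is the distance of $\T_{u(x)}\Y$ and {\rm ap\,lim} is the approximate limit.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:taylor} with functions $\varphi^i$ equal to the coordinates on a large ball. By Fubini's theorem, for a.e.\ $x$ the quotient has essential limit zero along a.e.\ ray. Truncating it at 1 and integrating in polar coordinates gives the claim.
\end{proof}

\end{document}
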